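\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\def\Pro{\mathbb P}\def\E{\mathbb E}\def\R{\mathbb R}\def\T{\mathbb T}
\def\e{\varepsilon}\def\cL{\mathcal L}\def\W{\mathcal W}\def\G{\mathcal G}
\def\cN{\mathcal N}\def\p{\mathfrak p}\def\one{\mathbf 1}

\begin{document}
\title{The infinite-volume limit of the stochastic heat equation with explosive drift conditioned on survival}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the stochastic heat equation with additive white noise and a convex explosive drift, conditioned to survive on a torus of side $L$, converges as $L\to\infty$. The result covers drifts such as $f(u)=|u|^p-u$, $p\ge2$, in dimension one, and the dynamical $\Phi^3$ model in dimensions two and three. There is no smallness assumption, and the time horizon may grow with $L$ at any rate. The limit is a Markov process that solves the equation globally on $\R^d$ with one additional forcing term. In the stationary case this term is the unique one of least mean square that prevents explosion.
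\end{abstract}

\section{Introduction}
We construct the infinite-volume limit of the equation
\begin{equation}\label{eq:SPDE}
\frac{\partial u}{\partial t}=\frac12\Delta u+f(u)+\xi
\end{equation}
conditioned not to explode. Here $\xi$ is space-time white noise and $f$ is a convex function that violates the Osgood condition:
\begin{equation}\label{eq:nonosgood}
\int^\infty\frac{du}{f(u)}<+\infty .
\end{equation}
The motivating example is $f(u)=u^2-u$, for which $u=0$ is metastable. Its Wick-renormalized version in dimensions two and three is the dynamical $\Phi^3$ model.

For the diffusion $dX=(X^2-X)dt+dB$ the picture is classical. The process explodes almost surely. Conditioned on surviving to a late time $T$, its law at time $T$ converges to the Yaglom limit, and its law at times far from both $0$ and $T$ converges to a stationary process, the $Q$-process. Both limits are given by principal eigenfunctions. See \cite{CV} for a general theory.

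For \eqref{eq:SPDE}, Bonder and Groisman \cite{BoG} proved almost sure explosion on an interval under \eqref{eq:nonosgood}. On $\R^d$, Salins \cite{Sa} constructed global solutions for a large class of drifts for which the integral \eqref{eq:nonosgood} diverges. Multiplicative noise is treated in \cite{CH,CFHS}. When the integral converges and the drift is nondecreasing, Foondun and Nualart \cite{FN} showed that there is no global solution on the whole space. Foondun, Khoshnevisan and Nualart \cite{FKN} showed that on the line the explosion is instantaneous and occurs everywhere; see also \cite{JO}. Thus the infinite system has no unconditioned dynamics, even when the noise is so weak that each bounded piece of it is stable for a very long time. We ask whether it has a conditioned dynamics.

The same question arises in field theory. Greensite and Halpern \cite{GH} proposed to define theories whose action is unbounded below through the ground state of the Fokker--Planck Hamiltonian. Formally, the square of that ground state is the invariant law of the $Q$-process. Rigorous work on $\Phi^3$ has instead tamed the action by a nonlocal function of the $L^2$ norm; see \cite{OOT} for the three-dimensional torus. Seong and Sosoe \cite{SS} proved that the tamed $\Phi^3_2$ measure, with a large taming parameter, collapses to the zero field in infinite volume. Rider \cite{Ri} found the same collapse for the focusing quartic measure in dimension one.

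Quasi-stationary behavior of stochastic PDEs on a fixed bounded domain is studied in \cite{Ad,FT}. In our problem the killing rate is proportional to the volume, so the conditioning event has probability zero in the limit. We are not aware of an earlier infinite-volume limit for an explosive equation conditioned on survival. We prove that the conditioned process, the Yaglom limit and the $Q$-process all have such limits, along the full sequence and for every noise strength.

The proof starts from F\"ollmer's representation \cite{Fo,Le}: conditioning amounts to adding to \eqref{eq:SPDE} the adapted forcing $\theta$ of least mean square that prevents explosion. Since $f$ is convex, the forcings that prevent explosion form a convex set. Wick renormalization of $u^2$ subtracts a constant and preserves this convexity. So $\theta$ is a projection onto a convex set in a Hilbert space, and every nearly optimal forcing is close to it. We obtain nearly optimal forcings by cutting and pasting solutions from other volumes and other time intervals. Barashkov and Gubinelli \cite{BG} used a convex control problem of Bou\'e--Dupuis type \cite{BD} to take the infinite-volume limit of the exponential model. Their action is convex. Ours is not, and the linearized equation can be unstable, so convergence of the forcings does not directly give convergence of the solutions. We obtain the latter from strict convexity of $f$ and a proof that the limiting forcing is strictly negative.

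Section \ref{S:assum} states the results and Section \ref{S:ex} gives examples. Section \ref{S:conv} removes the noise by a change of variables, and Section \ref{S:det} contains the pathwise estimates. Section \ref{S:drift} studies the optimal forcing on a torus. Section \ref{S:comp} compares different time intervals and volumes. The three theorems are proved in Sections \ref{S:proof1}--\ref{S:proof3}.

\section{Assumptions and the results}\label{S:assum}
\begin{assumption}\label{as}
One of the following holds.
\begin{enumerate}
\item[(A)] $d=1$, and $f\in C^1(\R)$ is strictly convex, grows at most polynomially, and satisfies
\[\liminf_{|u|\to\infty}\frac{f(u)}{u^2}>0,\qquad \liminf_{u\to+\infty}\frac{uf'(u)}{f(u)}>1.\]
\item[(B)] $d\in\{2,3\}$ and $f(u)=\lambda\,{:}u^2{:}+\mu u+\nu$ with $\lambda>0$ and $\mu,\nu\in\R$. The renormalization constant, given in Section \ref{S:conv}, does not depend on the volume.
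\end{enumerate}
\end{assumption}
Assumption \ref{as} is in force throughout. It is invariant under $f\mapsto f(\sigma\,\cdot)/\sigma$, so the results apply to the noise $\sigma\xi$ for every $\sigma>0$.

A \emph{problem} is a quadruple $\p=(L,s,T,u_0)$ of real numbers with $L\ge100$ and $s<T$. Solve \eqref{eq:SPDE} on $\T_L=\R^d/L\mathbb Z^d$ with the constant initial datum $u(s)=u_0$, and let $\tau_L$ be the explosion time. Let $\Pro^\p$ be the law of the solution on $[s,T]$, viewed as a periodic field, conditioned on $\tau_L>T$.

We consider sequences $\p_n=(L_n,s_n,T_n,u_0)$ such that
\begin{equation}\label{eq:seq}
L_n\to\infty,\qquad s_n\equiv s\ \text{ or }\ s_n\to s=-\infty,\qquad T_n\equiv T\ \text{ or }\ T_n\to T=+\infty,
\end{equation}
and we put $I=[s,T]\cap\R$. The limit will solve
\begin{equation}\label{eq:forced}
\frac{\partial u}{\partial t}=\frac12\Delta u+f(u)+\theta+\xi
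\end{equation}
with a locally square integrable forcing $\theta$. In case (A) a solution is a continuous weak solution. Definition \ref{def:sol} covers both cases.

\begin{theorem}\label{thm:main}
Let $\p_n$ satisfy \eqref{eq:seq}. On one probability space there exist a white noise $\xi$, fields $u,\theta$ on $I\times\R^d$, and fields $u_n$ with laws $\Pro^{\p_n}$, with the following properties.
\begin{enumerate}
\item[(i)] For every compact interval $J\subset I$ and closed cube $B$, $u_n-u\to0$ in probability. The convergence is in $C(J\times B)$ in case (A) and in $C(J;L^4(B))$ in case (B).
\item[(ii)] The field $u$ solves \eqref{eq:forced} on all of $I\times\R^d$. Moreover $\E\int_{J\times B}\theta^2<\infty$, and almost surely $\theta<0$ almost everywhere.
\item[(iii)] The pair $(u,\theta)$ is an adapted function of $\xi$. This function depends only on $I$ and, if $s>-\infty$, on $u_0$. It commutes with spatial translations, and with time translations if $I=\R$. In particular $(u,\theta)$ is stationary and mixing under these translations.
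\end{enumerate}
\end{theorem}

\begin{corollary}
Start \eqref{eq:SPDE} on $\T_L$ at time $0$ from a constant. The law of $u(T)$ given $\tau_L>T$ converges as $L,T\to\infty$. The law of $u(t+\cdot)$ given $\tau_L>T$ converges as $L,t,T-t\to\infty$. Neither limit depends on the initial constant or on the relative rates.
\end{corollary}
These are the cases $I=(-\infty,0]$ and $I=\R$, after a shift of time. The limits do not collapse: by Definition \ref{def:sol} they have the local roughness of the linear equation.

The next theorem characterizes the stationary limit without reference to tori. For a stationary field, $\E\theta^2$ means $\E\int_{[0,1]^{1+d}}\theta^2$.

\begin{theorem}\label{thm:uniq}
Let $(u,\theta)$ be the limit for $I=\R$. For the solution started from a constant at time $0$,
\[\lim_{L,T\to\infty}-\frac{\log\Pro(\tau_L>T)}{TL^d}=\frac12\E\theta^2\in(0,\infty).\]
Let $(u',\theta')$ be any solution of \eqref{eq:forced} on $\R\times\R^d$ that is adapted to a filtration in which $\xi$ is a white noise, and suppose that $(\xi,u',\theta')$ is stationary in space and time. Then $\E\theta'^2\ge\E\theta^2$, with equality only if $(u',\theta')=(u,\theta)$.
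\end{theorem}

\begin{theorem}\label{thm:markov}
For every $I$ and $t_0\in I$, the restriction of $(u,\theta)$ to $t>t_0$ is a function of $u(t_0)$ and of the noise after $t_0$. In particular $u$ is a Markov process.
\end{theorem}

\begin{remark}
We do not prove that the limit has the formal perturbation series considered in \cite{GH}, and we make no claim about reflection positivity.
\end{remark}

\section{Examples}\label{S:ex}
\begin{example}
Case (A) contains every convex polynomial of degree at least two, and $f(u)=|u|^p+\mu u+\nu$ for $p\ge2$. No stable zero of $f$ is required. For $f(u)=u^2+1$ every solution of the ordinary differential equation explodes, and the conditioned field still has a stationary limit.
\end{example}
\begin{example}
The drift $f(u)=u^3-u$ is not convex, and the method does not apply to it.
\end{example}

\section{Stochastic convolution and a change of variables}\label{S:conv}
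Write $\cL=\partial_t-\frac12\Delta$. Let $K$ be the heat kernel multiplied by a smooth cutoff that equals one near the origin and is supported in $[-1,1]^{1+d}$. Then $\cL K=\delta+H$ with $H\in C_c^\infty$. We work on $\T_L$ or on $\R^d$, set the noise to zero before time $s$, and define $Z=K*\xi$. Let $\zeta(t)=u_0\zeta_0(t-s)$, where $\zeta_0$ is smooth, $\zeta_0(0)=1$ and $\zeta_0=0$ on $[1,\infty)$. If $s=-\infty$, let $\zeta=0$.

We will substitute
\begin{equation}\label{eq:ansatz}
u=Z+a^{-1}(Y+w)
\end{equation}
to turn \eqref{eq:forced} into
\begin{equation}\label{eq:w}
\cL_bw:=\cL w-b\cdot\nabla w=F(w)+a\theta,\qquad w(s)=0 .
\end{equation}
The initial condition is omitted if $s=-\infty$. The dependence of $F$ on $(t,x)$ is suppressed.

In case (A) take $a=1$, $b=0$, $Y=\zeta$, $c_1=0$, $c_0=-H*\xi-\dot\zeta$ and
\[F(w)=f(Z+Y+w)+c_0.\]

In case (B) we combine the decomposition of \cite{DD} with an exponential transform as in \cite{HL,JP}. A subscript $\e$ denotes spatial mollification, and ${:}u^2{:}$ stands for $u^2-C_\e$ with $C_\e=\|K_\e\|^2_{L^2}$. Let $\mathcal C^\gamma$ be the local parabolic H\"older spaces and let $\kappa>0$ be small. We use three standard facts; see \cite{Ha}.
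\begin{itemize}
\item $Z_\e$ and $Z_\e^2-\E Z_\e^2$ converge in $\mathcal C^{-1/2-\kappa}$ and $\mathcal C^{-1-\kappa}$ with all moments, and $Z$ is continuous in time with values in distributions.
\item Convolution with $K$ gains two derivatives.
\item The product $\mathcal C^\gamma\times\mathcal C^{\gamma'}\to\mathcal C^{\gamma\wedge\gamma'}$ is continuous if $\gamma+\gamma'>0$.
\end{itemize}
The function $C_\e-\E Z_\e(t)^2$ converges pointwise for $t>s$ and is uniformly $O((t-s)^{-1/2})$. Hence
\[\Xi=\lim_{\e\to0}\big[\lambda(Z_\e^2-C_\e\one_{t>s})+\mu Z_\e\big]\]
exists in $\mathcal C^{-1-\kappa}$. Define
\begin{gather*}
X=2\lambda K*Z\in\mathcal C^{3/2-\kappa},\qquad a=e^{-X},\qquad b=\nabla X,\\
Y_1=K*(a\Xi)\in\mathcal C^{1-\kappa},\qquad Y_2=K*(b\cdot\nabla Y_1)\in\mathcal C^{2-\kappa},\qquad Y=Y_1+Y_2+\zeta,\\
c_1=\mu+\tfrac12|b|^2-2\lambda H*Z,\qquad c_0=b\cdot\nabla Y_2+a(\nu-H*\xi)-H*(a\Xi+b\cdot\nabla Y_1)-\dot\zeta,\\
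F(w)=\lambda a^{-1}(Y+w)^2+c_1(Y+w)+c_0 .
\end{gather*}
For mollified noise, the identity
\[\cL(e^Xv)=e^X\big(\cL_bv+(\cL X-\tfrac12|b|^2)v\big)\]
shows that \eqref{eq:forced} and \eqref{eq:w} are equivalent. The coefficients $a,b,Y,c_0,c_1$ of the mollified noise converge locally uniformly in probability.

A \emph{cylinder} is the product of a bounded interval and a cube. We write $Q\Subset Q'$ if $\bar Q$ lies in the interior of $Q'$. Integrals and norms over cylinders are always restricted to $s\le t\le T$. Let $\W(Q)$ be the space of $w$ with $w,\partial_tw,\nabla w,D^2w\in L^2(Q)$. For $d\le3$,
\begin{equation}\label{eq:embed}
\W\subset C_tH^1_x\cap L^2_tL^\infty_x .
\end{equation}
The embeddings of $\W$ into $C_tL^4_x$, into $L^2_tH^1_x$ and, for $d=1$, into $C(\bar Q)$ are compact. In particular $F(w)\in L^2$ for $w\in\W$.

\begin{definition}\label{def:sol}
A field $u$ solves \eqref{eq:forced} if it has the form \eqref{eq:ansatz}, where $w$ is locally in $\W$ and solves \eqref{eq:w}.
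\end{definition}
On a torus with $\theta=0$ this is the usual solution. In case (B) it is the limit of the mollified solutions before explosion, since local solutions of \eqref{eq:w} depend continuously on the coefficients.

Let $\cN=1+a+a^{-1}+|b|+|Y|+|c_0|+|c_1|$, with $|Z|$ added in case (A). The letter $N$ denotes a field $C\cN^k$, where $C$ and $k$ may change from one occurrence to the next, and $N_Q=\sup_QN$. Constants may depend on $f$, $d$, a bound on $|u_0|$ and the shapes of the cylinders. They do not depend on $L$, $s$, $T$ or the positions of the cylinders unless we say so.

\begin{lemma}\label{lem:coef}
The coefficients are continuous and adapted. Their values at a point depend only on the noise at $\ell^\infty$ distance less than $5$, and for $t\ge s+5$ they do not depend on $s$ or $u_0$. Every $N_Q$ satisfies $\E N_Q\le C$. The function $F$ is strictly convex in $w$, $|F(0)|\le N$, and there is $\alpha\in(0,\frac12]$ such that
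\begin{align}
F(w)&\ge w^2/N-N&&(w\in\R),\label{eq:F1}\\
wF_w(w)-(1+\alpha)F(w)&\ge w^2/N-N&&(w\ge0).\label{eq:F2}
\end{align}
\end{lemma}
\begin{proof}
Each coefficient involves at most four successive convolutions with $K$ or $H$. The moment bounds follow from the facts above and the Gaussian tail of $\sup_Q|X|$. The bounds on $F$ are immediate, except for \eqref{eq:F2} in case (A). There choose $\alpha$ with $uf'(u)\ge(1+3\alpha)f(u)$ for large $u$. If $w\ge C\cN$ and $u=Z+Y+w$, then $wF_w(w)\ge(1+2\alpha)f(u)$ and $f(u)\ge cw^2$. If $0\le w\le C\cN$, all terms in \eqref{eq:F2} are bounded by some $N$.
\end{proof}

\section{Deterministic forcing}\label{S:det}
In this section the noise is fixed. A \emph{supersolution with forcing} $\vartheta\in L^2$ is a function $v\in C_tL^2_x\cap L^2_tH^1_x$ such that $F(v)\in L^2$, $v(s)=0$, and $\cL_bv\ge F(v)+a\vartheta$ in distributions. Define the convexity gap
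\[\G(v,v')=\min\Big\{1,\ a^{-1}\Big[\tfrac12F(v)+\tfrac12F(v')-F\big(\tfrac{v+v'}2\big)\Big]\Big\}\ge0 .\]
Let $v,v'$ be supersolutions with forcings $\vartheta,\vartheta'$, and let $\chi(t)\in[0,1]$ be Lipschitz. By convexity, $v+\chi(v'-v)$ is a supersolution with forcing
\begin{equation}\label{eq:mix}
\vartheta+\chi(\vartheta'-\vartheta)+a^{-1}\dot\chi\,(v'-v)+\one_{\{\chi=1/2\}}\G(v,v').
\end{equation}

Call $\theta\in L^2([s,T]\times\T_L)$ \emph{safe} if \eqref{eq:w} has a solution in $\W([s,T]\times\T_L)$. Thus $\tau_L>T$ exactly when $0$ is safe.

\begin{lemma}\label{lem:safe}
If $v$ is a supersolution on $[s,T]\times\T_L$ with forcing $\vartheta$, then every $\theta\le\vartheta$ in $L^2$ is safe, and its solution satisfies $w\le v$. The safe set is open and convex.
\end{lemma}
\begin{proof}
The map $w\mapsto b\cdot\nabla w+F(w)$ is locally Lipschitz from $H^1$ to $L^2$. So there is a unique maximal solution, it depends continuously on $\theta$, and the safe set is open.

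On $\{w>v\}$ we have $F(w)-F(v)\le F_w(w)(w-v)$. By \eqref{eq:embed}, $F_w(w)\in L^1_tL^\infty_x$ locally before the explosion time. Testing the inequality for $w-v$ with $(w-v)_+$ and using Gr\"onwall's lemma gives $w\le v$. Similarly $w\ge\underline w$, where $\underline w\in\W$ solves $\cL_b\underline w=-N+a\theta$ with $\underline w(s)=0$. By convexity, $-N\le F(w)\le F(v)\vee F(\underline w)$. Thus $F(w)$ is in $L^2$ on the whole interval of existence, and the linear estimate in $\W$ excludes explosion. Convexity of the safe set follows from \eqref{eq:mix}.
\end{proof}

The next three estimates are local. The first is a version of the test function method \cite{MP}.

\begin{lemma}\label{lem:kaplan}
Let $Q\Subset Q'\subset\{t\le T\}$ and let $w\in\W(Q')$ solve \eqref{eq:w}. Then
\[\int_Q(w^2+\theta_+)\le N_{Q'}\Big(1+\int_{Q'}\theta_-\Big).\]
\end{lemma}
\begin{proof}
Choose $g$ with $g(0)=0$, $g''(y)=-(1+y^2)^{-3/4}$ and $1\le g'\le C$. Young's inequality gives
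\[g'(w)\,b\cdot\nabla w-\tfrac12g''(w)|\nabla w|^2\ge-N(1+|w|^{3/2}).\]
With \eqref{eq:F1}, this yields $\cL g(w)\ge(w^2+\theta_+)/N-N(1+\theta_-)$. Multiply by $\phi^4$, where $\phi\in C_c^\infty(Q';[0,1])$ equals one on $Q$, and integrate by parts. There is no boundary term because $w(s)=0$. The left side is at most $C\int|w|\phi^2$, which is absorbed by $\int w^2\phi^4/N_{Q'}$.
\end{proof}

\begin{lemma}\label{lem:energy}
Let $Q\Subset Q'$ and let $v\le M$ be a supersolution on $Q'$ with forcing $\vartheta$. Then
\[\int_Q(v^2+|\nabla v|^2)\le C_MN_{Q'}\Big(1+\int_{Q'}|\vartheta|^{3/2}\Big).\]
If $v$ is a solution, then $\|v\|_{\W(Q)}$ is bounded in terms of $M$, $\sup_{Q'}\cN$ and $\|\vartheta\|_{L^2(Q')}$.
\end{lemma}
\begin{proof}
Allow $N$ to depend on $M$. By \eqref{eq:F1}, $y=M-v\ge0$ satisfies
\begin{equation}\label{eq:y}
\cL y+y^2/N\le N(1+|\nabla y|+|\vartheta|).
\end{equation}
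Test with $\phi^6y$, where $\phi$ is as above. The boundary term at time $T$ has a favorable sign, and the one at time $s$ is at most $CM^2$. After absorbing the cross terms in $\nabla y$, we get
\[\int\phi^6\big(|\nabla y|^2+y^3\big)\le N_{Q'}\Big(1+\int\phi^4y^2+\int\phi^6y(1+|\vartheta|)\Big).\]
Young's inequality and the cubic term give the first claim.

For the second claim use intermediate cylinders. By the first claim and \eqref{eq:y}, $\cL(\phi y)$ is bounded above by a function with controlled $L^2$ norm. Hence $0\le\phi y\le\bar y$, where $\bar y$ solves a linear heat equation and has controlled norm in $\W$. By \eqref{eq:embed} this bounds $F(v)$ in $L^2$ on $\{\phi=1\}$. The interior $L^2$ estimate for $\cL$ finishes the proof.
\end{proof}

The last estimate makes a solution bounded above in a chosen region, at a cost supported near that region. It is a localized form of the concave truncation of Brezis, Cazenave, Martel and Ramiandrisoa \cite{BCMR}.

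\begin{lemma}\label{lem:cap}
Let $w\in\W$ be a supersolution with forcing $\vartheta\le1$. Let $\e\in(0,1]$, and let $\chi(t,x)\in[0,1]$ have first and second derivatives bounded by $C$. Then
\[\Phi=w\,(1+\e\chi^6w_+^\alpha)^{-1/\alpha}\]
is a supersolution with forcing $\vartheta-\e N\chi$. Moreover $\Phi=w$ where $\chi=0$, and $\Phi\le\e^{-1/\alpha}$ where $\chi=1$.
\end{lemma}
\begin{proof}
Assume first that $\inf\chi>0$. Put $\eta=\e\chi^6$ and $\beta=\eta^{-1/\alpha}$. Then $\Phi=(w^{-\alpha}+\beta^{-\alpha})^{-1/\alpha}$ for $w>0$ and $\Phi=w$ for $w\le0$. This is a concave $C^1$ function of $(w,\beta)$ with bounded gradient. Therefore
\[\cL_b\Phi\ge\Phi_w\,(F(w)+a\vartheta)+\Phi_\beta\,\cL_b\beta\]
in distributions. Where $w\le0$ the right side equals $F(\Phi)+a\vartheta$. Where $w>0$ we have
\[\Phi_w=(\Phi/w)^{1+\alpha},\quad 0\le1-\Phi_w\le C\eta\Phi^\alpha,\quad\beta\Phi_\beta=\eta\Phi^{1+\alpha},\quad|\cL_b\beta|\le N\beta\chi^{-2}.\]
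Since $\int_\Phi^wy^{-1-\alpha}dy=\eta/\alpha$, inequality \eqref{eq:F2} gives
\[\Phi_wF(w)-F(\Phi)=\Phi^{1+\alpha}\int_\Phi^w\frac{yF_w(y)-(1+\alpha)F(y)}{y^{2+\alpha}}\,dy\ge\frac\eta\alpha\Big(\frac{\Phi^{2+\alpha}}N-N\Phi^\alpha\Big).\]
Using $\vartheta\le1$ and Young's inequality, we see that the right side above exceeds $F(\Phi)+a\vartheta$ by at least
\[\eta\big(\Phi^{2+\alpha}/N-N\chi^{-2}\Phi^{1+\alpha}-N\Phi^\alpha\big)\ge-N\eta\chi^{-4-2\alpha}\ge-\e N\chi .\]

In general, replace $\chi$ by $(\chi+\kappa)/(1+\kappa)$ and let $\kappa\to0$. The passage to the limit is justified by $|\Phi|\le|w|$ and $|\nabla\Phi|\le|\nabla w|+C|w|^{1+\alpha/6}$. The latter holds because $\eta\Phi^\alpha\le1$, so that $\eta\Phi^\alpha\le(\eta\Phi^\alpha)^{1/6}\le\chi w^{\alpha/6}$ where $w>0$.
\end{proof}

\section{The optimal forcing on a torus}\label{S:drift}
Fix a problem $\p$ and let $A^\p=-\log\Pro(\tau_L>T)$. Let $\gamma$ be the law of white noise on $[s,T]\times\T_L$. We use two facts from \cite{Fo} and \cite[Proposition 1 and Theorem 2]{Le}. Their proofs, by Girsanov's theorem and martingale representation, apply equally to cylindrical Wiener processes.
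\begin{itemize}
\item If $\xi$ is a white noise in some filtration and $\vartheta$ is progressive, then the relative entropy of the law of $\xi+\vartheta$ with respect to $\gamma$ is at most $\frac12\E\int\vartheta^2$.
\item Every law of finite relative entropy is, on some filtered space, the law of such a $\xi+\vartheta$ with equality.
\end{itemize}

\begin{proposition}\label{prop:opt}
There is an adapted function $\theta=\theta^\p\le0$ of $\xi$ that commutes with the translations of $\T_L$, is almost surely safe, and satisfies $\frac12\E\int\theta^2=A^\p<\infty$. The law of $\xi+\theta$ is $\gamma(\,\cdot\mid\tau_L>T)$, and the solution of \eqref{eq:forced} has law $\Pro^\p$.

Suppose that $\xi$ is a white noise in some filtration, $\vartheta$ is progressive, $\E\int\vartheta^2<\infty$, and almost surely there is a supersolution with forcing $\vartheta$. Then
\begin{equation}\label{eq:VI}
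\E\int\theta\,(\vartheta-\theta)\ge0 .
\end{equation}
\end{proposition}
\begin{proof}
Call $\vartheta$ admissible if it is progressive, almost surely safe, and $\E\int\vartheta^2<\infty$. By Lemma \ref{lem:noise}(a) in the appendix, the law of $\xi+\vartheta$ is then carried by $\{\tau_L>T\}$. Its entropy is therefore at least $A^\p$, and so $\frac12\E\int\vartheta^2\ge A^\p$. The forcing $\theta^0=-F(0)/a$ is admissible, with solution $w=0$. Hence $A^\p<\infty$. The conditioned noise has entropy $A^\p$, so on some filtered space it equals $\xi+\theta$ for an admissible $\theta$ with $\frac12\E\int\theta^2=A^\p$.

The field $\bar\theta=\E[\theta\mid\xi]$ is adapted to $\xi$, because the future noise is independent of the past. The safe set depends only on $\xi$ and is open and convex, so it contains $\bar\theta$. Minimality gives $\E\int\bar\theta^2\ge\E\int\theta^2$, and hence $\theta=\bar\theta$.

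Thus $\theta$ can be defined on any filtered space carrying $\xi$. There it is the unique element of least norm in the convex set of admissible forcings. This gives \eqref{eq:VI} and the translation property. Finally $\theta\wedge0$ is admissible, so $\theta\le0$.
\end{proof}

Let $w=w^\p$ be the solution with forcing $\theta^\p$, and put
\[e(t)=L^{-d}\,\E\int_{\T_L}\theta(t)^2,\qquad m(t)=L^{-d}\,\E\int_{\T_L}a^{-2}w(t)^2 .\]
By translation invariance, $\T_L$ may be replaced in these averages by any cube.

\begin{lemma}\label{lem:bounds}
For every interval $J$ of length one, $\int_Je\le C$ and $\int_{J\cap\{t\le T-1\}}m\le C$.
\end{lemma}
\begin{proof}
For $t\le T-2$, Lemma \ref{lem:kaplan} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:m}
\int_t^{t+1}m\le C+C\Big(\int_{t-1}^{t+2}e\Big)^{1/2}.
\end{equation}
Fix $t_0\le T-1$ and let $\chi(t)=\exp(-|t\wedge(T-1)-t_0|)$. Apply \eqref{eq:VI} to \eqref{eq:mix} with $v=w$, $v'=0$ and $\vartheta'=\theta^0$. We get
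\[\int\chi e\le C\int\chi\sqrt e+\int|\dot\chi|\sqrt{em}.\]
Since $|\dot\chi|\le\chi\one_{t<T-1}$ and $\int_s^T\chi\le3$, it follows that $\int\chi e\le C+C\int_{t<T-1}\chi m$. Summing \eqref{eq:m} with the weights $\chi$ bounds the last integral by $C+C(\int\chi e)^{1/2}$. So $\int\chi e\le C$ uniformly in $t_0$, and both claims follow.
\end{proof}

\begin{lemma}\label{lem:tight}
For every cylinder $Q$, the norms $\|w^{\p_n}\|_{\W(Q)}$ are bounded in probability along any sequence \eqref{eq:seq}.
\end{lemma}
\begin{proof}
Take $Q\Subset Q'\Subset Q''$, $\delta\in(0,1)$ and $h=\delta\one_{Q''}$. Let $\mathcal S$ be the set of noises for which $\tau_L>T$. By Lemmas \ref{lem:safe} and \ref{lem:noise}(a), $\mathcal S-h\subset\mathcal S$ up to a null set. The Cameron--Martin formula, Jensen's inequality and Lemma \ref{lem:bounds} give
\[\Pro(\theta+h\text{ is safe})=\frac{\gamma(\mathcal S-h)}{\gamma(\mathcal S)}=\E\,e^{\langle\xi+\theta,h\rangle-\|h\|^2/2}\ge e^{\E\langle\theta,h\rangle-\|h\|^2/2}\ge1-C\delta .\]
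On this event apply Lemma \ref{lem:cap} to the solution with forcing $\theta+h\le1$. Take $\chi$ supported in $Q''$ and equal to one on $Q'$, and $\e=\delta/N_{Q''}$. The resulting supersolution has forcing at least $\theta$. By Lemma \ref{lem:safe}, $w\le(N_{Q''}/\delta)^{1/\alpha}$ on $Q'$. Now apply Lemmas \ref{lem:energy} and \ref{lem:bounds}.
\end{proof}
In this lemma $Q$ may contain the terminal time. This is needed for the Yaglom limit.

\section{Comparison of time intervals and of volumes}\label{S:comp}
\begin{proposition}\label{prop:time}
Let $(w,\theta)$ and $(w',\theta')$ belong to two problems with the same torus and the same noise. Let $\psi:\R\to[0,1]$ be Lipschitz. Assume that $\psi=0$ on $(-\infty,s\vee s'+5]$, unless $(s,u_0)=(s',u_0')$. Assume also that $\psi$ is constant on $[T\wedge T'-1,\infty)$, and that this constant is zero unless $T=T'$. Then, for every cube $B$,
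\[\E\int_{\{\psi=1\}\times B}\big[(\theta-\theta')^2+|\theta|\,\G(w,w')\big]\le C|B|\sum_{k\in\mathbb Z}\sup_{[k,k+1]}\dot\psi^2 .\]
\end{proposition}
\begin{proof}
The two problems have the same coefficients on the support of $\psi$. Let $\chi=\psi^2/2$. Use $w+\chi(w'-w)$ in \eqref{eq:VI} for the first problem and $w'+\chi(w-w')$ for the second, with the forcings \eqref{eq:mix}. Adding the two inequalities and using $\theta,\theta'\le0$ gives
\begin{equation}\label{eq:two}
\E\int\Big[\frac{\psi^2}2(\theta-\theta')^2+\one_{\{\psi=1\}}|\theta|\,\G(w,w')\Big]\le\E\int\psi\dot\psi\,(\theta-\theta')\,a^{-1}(w'-w).
\end{equation}
The right side is at most $\frac14\E\int\psi^2(\theta-\theta')^2+\E\int\dot\psi^2a^{-2}(w'-w)^2$. Lemma \ref{lem:bounds} and translation invariance finish the proof.
\end{proof}

For a cube $\Lambda$ of side $L$, let $\varrho(x)$ be the $\ell^\infty$ distance from $x$ to the complement of $\Lambda$, and let $\Lambda^\circ=\{\varrho>10\}$. The periodic extension of a whole-space noise $\xi$ restricted to $\Lambda$ is a white noise on $\T_L$. On $\{\varrho>5\}$ it has the same coefficients as $\xi$.

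\begin{proposition}\label{prop:vol}
Let $(w,\theta)$ belong to the problem $\p=(L,s,T,u_0)$ driven by this periodic noise. Let $w'\in\W$ be an adapted supersolution on $[s,T]\times\{\varrho>5\}$ with a progressive forcing $\theta'\le0$. Suppose that $\E\int_Q\theta'^2\le C_0$ for all unit cylinders $Q$. Then, with $C$ depending on $C_0$,
\[\E\int_{[s,T]\times\Lambda^\circ}\big[(\theta-\theta')^2+|\theta|\,\G(w,w')\big]\le\E\int_{[s,T]\times\Lambda^\circ}\theta'^2-2A^\p+C(1+T-s)L^{d-1}.\]
\end{proposition}
\begin{proof}
Apply Lemma \ref{lem:cap} to $w'$ with $\e=1$ and a spatial cutoff that equals one on $\{\varrho\le9\}$ and zero on $\Lambda^\circ$. The result $\Phi$ is adapted, equals $w'$ on $\Lambda^\circ$, and is at most one on $\{5<\varrho\le9\}$.

Let $\phi(x)\in[0,1]$ vanish on $\{\varrho\le7\}$ and equal one on $\{\varrho\ge8\}$, and set $\hat w=\phi\Phi$. We have
\[\cL_b\hat w=\phi\,\cL_b\Phi+\Phi\,\cL_b\phi-\nabla\phi\cdot\nabla\Phi,\qquad F(\hat w)\le\phi F(\Phi)+(1-\phi)F(0).\]
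So $\hat w$ is a supersolution on the torus. Its forcing $\hat\theta$ is progressive, equals $\theta'$ on $\Lambda^\circ$, and elsewhere satisfies
\[|\hat\theta|\le|\theta'|\one_{\varrho\ge7}+N+N(|\Phi|+|\nabla\Phi|)\one_{7\le\varrho\le8}.\]
Cover the complement of $[s,T]\times\Lambda^\circ$ by $C(1+T-s)L^{d-1}$ small cylinders of a fixed shape. On each of them $\E\int\hat\theta^2\le C$. This follows from Lemma \ref{lem:energy} with $M=1$ and H\"older's inequality, since $N_{Q'}$ has all moments and $3/2<2$.

Apply \eqref{eq:VI} to the midpoint of $w$ and $\hat w$. By \eqref{eq:mix}, $\E\int\theta(\hat\theta-\theta)\ge2\E\int|\theta|\G(w,\hat w)$. Therefore
\[\E\int\hat\theta^2-2A^\p=\E\int\big[(\hat\theta-\theta)^2+2\theta(\hat\theta-\theta)\big]\ge\E\int\big[(\hat\theta-\theta)^2+4|\theta|\G(w,\hat w)\big],\]
which proves the claim.
\end{proof}

\section{Existence of the limit -- Proof of Theorem \ref{thm:main}}\label{S:proof1}
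Let $\xi$ be a white noise on $\R\times\R^d$ and let $\Lambda_L=[-L/2,L/2)^d$. Let $U_n$ be uniform on $\Lambda_{L_n}$, independent of each other and of $\xi$. Drive $\p_n$ by the periodic extension of $\xi$ restricted to $U_n+\Lambda_{L_n}$, and let $\theta_n,w_n,u_n$ be the fields of Proposition \ref{prop:opt}. On a fixed cylinder and for large $n$, their coefficients are those of $\xi$ outside an event of probability $O(1/L_n)$.

\medskip\noindent\emph{Step 1: a distance.} Fix a cylinder $Q$. For two pairs $(w,\theta)$ and $(w',\theta')$, the first of which belongs to a problem, put
\begin{align*}
D&=\E\int_Q\big[(\theta-\theta')^2+|\theta|\,\G(w,w')\big],\\
\mathsf d&=\|\theta-\theta'\|_{L^2(\Omega\times Q)}+\|\theta\arctan w-\theta'\arctan w'\|_{L^1(\Omega\times Q)}.
\end{align*}
We claim that $\mathsf d\to0$ as $D\to0$, uniformly over the pairs. If $|\arctan w-\arctan w'|\ge\e$, then the interval between $w$ and $w'$ contains an interval of length $\e/2$ inside a compact set that depends only on $\e$. The midpoint gap of a convex function increases with the interval. By strict convexity, $\G(w,w')\ge c(\e,M)>0$ at such points, provided $\cN\le M$. Hence
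\[\E\int_Q|\theta|\,|\arctan w-\arctan w'|\le\E\int_Q|\theta|\,(\e+\pi\one_{\cN>M})+\frac{\pi D}{c(\e,M)}.\]
The claim follows from Lemmas \ref{lem:coef} and \ref{lem:bounds}.

\medskip\noindent\emph{Step 2: the sequence is Cauchy for $\mathsf d$.} Suppose first that $s$ and $T$ are fixed, and let constants depend on them. Write $\mathsf a_L=2A^\p/L^d$, which is bounded by Lemma \ref{lem:bounds}. Take tori of sides $L\le L'$, built from cubes centered at $y$ and $y'$. Let $h(y,y')$ be the expectation of the integrand of $D$ at $x=0$, integrated over $[s,T]$. The corresponding value at $x$ is $h(y-x,y'-x)$, and $h\le C$.

Whenever $\Lambda_L\subset z+\Lambda_{L'}$, Proposition \ref{prop:vol} applies to the solution on the larger torus and gives
\[0\le L^{-d}\int_{\Lambda_L^\circ}h(y,y+z)\,dy\le\mathsf a_{L'}-\mathsf a_L+C/L .\]
In particular $\limsup\mathsf a_L\le\liminf\mathsf a_{L'}$, so $\mathsf a_L$ converges.

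Now let the centers $U,U'$ be independent and uniform, and let $x$ lie in the base of $Q$. Except with probability $O(1/L+L/L')$, the pair $(U-x,U'-x)$ has the form $(y,y+z)$ with $y\in\Lambda_L^\circ$ and $z$ as above. The density of $(y,z)$ is at most $(LL')^{-d}$, and the set of such $z$ has volume at most $L'^d$. Thus
\[D\le C\big(|\mathsf a_{L'}-\mathsf a_L|+1/L+L/L'\big).\]
Compare $\p_n$ and $\p_m$ with $\p_k$ and let $k\to\infty$ first. By Step 1 the sequence is Cauchy.

In general, define $\p_n^r$ from $\p_n$ as follows. If $s=-\infty$, start from zero at time $-3r$. If $T=+\infty$, stop at time $3r$. Let $\psi=1$ on $[-r,r]$. On each unbounded side of $I$ let $\psi$ decrease linearly to zero over a length $r$, and on each bounded side let it remain one. For large $r$ and then large $n$, Proposition \ref{prop:time} gives $D\le C/r$ for the pair $\p_n,\p_n^r$. Since $(\p_n^r)_n$ is Cauchy for each $r$, so is $(\p_n)$.

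\medskip\noindent\emph{Step 3: dependence on the noise.} We have shown that $\theta_n\to\theta\le0$ in $L^2(\Omega\times Q)$ and that $\theta_n\arctan w_n$ converges in $L^1(\Omega\times Q)$. For every $k$ both limits are measurable with respect to $\xi$ and $(U_n)_{n\ge k}$. By the zero-one law, applied conditionally on $\xi$, they are functions of $\xi$. They are adapted.

Interlacing two sequences in Step 2 shows that the limits do not depend on the sequence. If $s=-\infty$ they do not depend on $u_0$, since $\p^r_n$ does not. For $I=\R$ it follows that they commute with time translations. Translating both $\xi$ and $U_n$ by $x$ translates $(w_n,\theta_n)$, and it changes the law of $U_n$ by $o(1)$ in total variation. So the limits commute with spatial translations. They are mixing because white noise is mixing.

\medskip\noindent\emph{Step 4: $\theta$ does not vanish on a time slab.} Let $Q\Subset Q'\Subset(s,T)\times\R^d$. By Lemma \ref{lem:noise}(a), $u_n$ also solves \eqref{eq:forced} with the noise decreased by $M\one_Q$ and with the forcing $\theta_n+M\one_Q$. Let $N^M$ be the constant of Lemma \ref{lem:kaplan}, computed from the decreased noise. That lemma gives
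\[M|Q|-\int_Q|\theta_n|\le N^M\Big(1+\int_{Q'}|\theta_n|\Big).\]
For large $n$ the law of $N^M$ does not depend on $n$. Choose $c$ with $\Pro(N^0\le c)>0$, and then $M=(2c+1)/|Q|$. By the Cameron--Martin theorem, $\Pro(N^M\le c)>0$. On that event $\int_{Q'}|\theta_n|\ge1$. Hence $\E\int_{Q'}|\theta|>0$. By spatial ergodicity,
\begin{equation}\label{eq:slab}
\Pro\big(\theta=0\text{ a.e.\ on }J\times\R^d\big)=0\quad\text{for every nondegenerate interval }J\subset I .
\end{equation}

\medskip\noindent\emph{Step 5: $\theta<0$ almost everywhere.} Take $t_0<t_1<t_2$ in $I$ and a cube $B_0$. Let $S$ be the random set where $\theta=0$ in $[t_0,t_1]\times B_0$. For large $n$ we regard $S$ as a subset of $[s_n,T_n]\times\T_{L_n}$ and solve there
\[\cL_b\phi_n+q_n\phi_n=(1\wedge a)\one_S,\qquad\phi_n(s_n)=0,\qquad q_n=1+\big(F_w(w_n-1)\big)_- .\]
The solution is adapted, and $0\le\phi_n\le1$ by the maximum principle. By convexity, $F(w_n)-F(w_n-\phi_n)\ge-(q_n-1)\phi_n$. Therefore $w_n-\phi_n$ is a supersolution with forcing $\theta_n-\one_S+(1\wedge a^{-1})\phi_n$. Then \eqref{eq:VI} gives
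\begin{equation}\label{eq:zero}
\E\int|\theta_n|(1\wedge a^{-1})\phi_n\le\E\int_S|\theta_n|\longrightarrow0 .
\end{equation}

Let $B\supset B_0$ be an open ball. Let $\phi$ solve $\cL_b\phi=(1\wedge a)\one_S$ on $[t_0,t_2]\times B$, with the coefficients of $\xi$ and zero initial and boundary values. With probability tending to one, the maximum principle gives
\[\phi_n\ge\phi\,\exp\Big(-\int_{t_0}^{t_2}\|q_n(t)\|_{L^\infty(B)}\,dt\Big).\]
The exponent is bounded in probability by Lemma \ref{lem:tight} and \eqref{eq:embed}. So \eqref{eq:zero} implies $\theta\phi=0$ almost everywhere.

If $|S|>0$, then $\phi>0$ on $(t_1,t_2]\times B$ by the strong maximum principle. Since $B$ is arbitrary, $\theta$ then vanishes on $(t_1,t_2]\times\R^d$. By \eqref{eq:slab}, $|S|=0$ almost surely.

\medskip\noindent\emph{Step 6: conclusion.} By Steps 3 and 5, $\arctan w_n$ converges in measure on $\Omega\times Q$. By Lemma \ref{lem:tight} and the compact embeddings of $\W$, the sequence $w_n$ converges in probability to some $w\in\W(Q)$. The convergence holds in $C_tL^4_x\cap L^2_tH^1_x$, and it is uniform if $d=1$. Hence $F(w_n)\to F(w)$ in $L^2(Q)$, and $w$ solves \eqref{eq:w}.

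Define $u$ by \eqref{eq:ansatz}. With probability tending to one, $u_n-u=a^{-1}(w_n-w)$ on $Q$. This proves (i) and (ii), and (iii) follows from Step 3.\qed

\section{Decay rate and uniqueness -- Proof of Theorem \ref{thm:uniq}}\label{S:proof2}
Let $\p=(L,0,T,u_0)$, so that $2A^\p/L^d=\int_0^Te$. By Step 3 and a shift of time, $\int_t^{t+1}e\to\E\theta^2$ whenever $L,t,T-t\to\infty$. All unit intervals contribute at most $C$, by Lemma \ref{lem:bounds}. Hence $2A^\p/(TL^d)\to\E\theta^2$. This number is positive because $\theta<0$.

Let $(u',\theta')$ be as in the theorem, with $\E\theta'^2<\infty$, and let $w'$ correspond to $u'$. Let $\chi(t)$ increase from zero at $t=5$ to one at $t=6$. By \eqref{eq:mix}, $\chi w'$ is a supersolution for the equation started at time $0$, with forcing
\[0\wedge\big(\theta^0+\chi(\theta'-\theta^0)+a^{-1}\dot\chi w'\big).\]
This forcing equals $\theta'\wedge0$ for $t>6$, and by Lemma \ref{lem:kaplan} it satisfies the hypothesis of Proposition \ref{prop:vol}. Thus, as $L,T\to\infty$,
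\[\frac1{TL^d}\,\E\int_{[6,T]\times\Lambda^\circ}\big[(\theta^\p-\theta'\wedge0)^2+|\theta^\p|\,\G(w^\p,w')\big]\le\E(\theta'\wedge0)^2-\E\theta^2+o(1).\]
The left side is nonnegative, so $\E\theta'^2\ge\E\theta^2$.

Suppose that equality holds. Then $\theta'\le0$ and the left side tends to zero. So we can choose unit time intervals in $[T/3,2T/3]$ on which the spatial average of the expected integrand tends to zero. By stationarity we may shift these intervals to $[0,1]$, and replace the spatial average by a uniform random center as in Step 2. We obtain a sequence \eqref{eq:seq} with $I=\R$ such that $D\to0$ for the pairs $(w_n,\theta_n)$ and $(w',\theta')$ on the unit cube. By Step 1, $\theta'=\theta$ and $\theta\arctan w'=\theta\arctan w$ there. Since $\theta<0$, we get $w'=w$. Stationarity extends both identities to $\R\times\R^d$.\qed

\section{The Markov property -- Proof of Theorem \ref{thm:markov}}\label{S:proof3}
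We first extend \eqref{eq:VI} to the limit $(w,\theta)$ on $I\times\R^d$.

\begin{lemma}\label{lem:VI2}
Let $v$ be locally in $\W$, and let it be a supersolution on $I\times\R^d$ with a forcing $\vartheta$ such that $\E\int_Q\vartheta^2<\infty$ for every cylinder $Q$. Suppose that $(v,\vartheta)$ is adapted to a filtration in which $\xi$ is a white noise, that $(\xi,v,\vartheta)$ is stationary in space, and that $(v,\vartheta)=(w,\theta)$ outside a bounded time interval. Then
\[\E\int_{I\times[0,1]^d}\theta(\vartheta-\theta)\ge0.\]
\end{lemma}
\begin{proof}
Let $I$ be bounded. Apply Proposition \ref{prop:vol} with the forcing $\vartheta\wedge0$, divide by $L^d$, and let $L\to\infty$. This gives $\E\int\vartheta^2\ge\E\int\theta^2$ on $I\times[0,1]^d$. Apply the same inequality to $w+\e(v-w)$ and let $\e\to0$.

If $I$ is unbounded, exhaust it by bounded intervals that share its finite endpoint, if there is one. Let $(w^r,\theta^r)$ be the corresponding limits. By Section \ref{S:proof1} and a diagonal argument, $\theta^r\to\theta$ in $L^2(\Omega\times Q)$ and $w^r\to w$ in measure.

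Choose $\chi(t)$ with bounded support that equals one where $(v,\vartheta)\ne(w,\theta)$ and within distance one of any finite endpoint of $I$. For large $r$, the bounded case applied to $w^r+\chi(v-w^r)$ gives
\[\E\int\theta^r\big[\chi(\vartheta-\theta^r)+a^{-1}\dot\chi(w-w^r)\big]\ge0 .\]
By Lemma \ref{lem:bounds} and Fatou's lemma, $a^{-1}\dot\chi(w-w^r)$ is bounded in $L^2$. It therefore tends to zero weakly, and we may let $r\to\infty$.
\end{proof}

Construct a white noise $\xi'$ as follows. Before $t_0$ it is a conditionally independent copy of $\xi$ given $u(t_0)$, chosen independently of the future noise. After $t_0$ it equals $\xi$. Let $(u',\theta')$ be the limit built from $\xi'$. Then $u'(t_0)=u(t_0)$, and $(\xi,\xi')$ is stationary in space. Each of the two noises is still a white noise if the past of the other is added to its filtration at time $t_0$.

By Lemma \ref{lem:noise}(b), the field that equals $u$ before $t_0$ and $u'$ afterwards solves \eqref{eq:forced} with noise $\xi$. Let $w^\dagger$ correspond to it, so that $a^{-1}(w^\dagger-w)=(u'-u)\one_{t>t_0}$.

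Let $r\ge5$. If $T<\infty$, let $\psi\equiv1$. Otherwise let $\psi$ equal one up to time $t_0+r$ and decrease linearly to zero at time $t_0+2r$. Apply Lemma \ref{lem:VI2} to $w+\frac12\psi^2(w^\dagger-w)$, and again with the roles of $\xi$ and $\xi'$ exchanged. The sum of the two inequalities is \eqref{eq:two} on $t>t_0$ and a unit cube, with $w^\dagger$ in place of $w'$. On the support of $\dot\psi$ the two noises have the same coefficients, so Lemma \ref{lem:bounds} and Fatou's lemma bound the right side as before. Hence
\[\E\int_{[t_0,t_0+r]\times[0,1]^d}\big[(\theta-\theta')^2+|\theta|\,\G(w,w^\dagger)\big]\le C/r .\]

Letting $r\to\infty$ gives $(u',\theta')=(u,\theta)$ after $t_0$. Given $u(t_0)$ and the future noise, these two pairs are independent and have the same law. They are therefore functions of $u(t_0)$ and the future noise.\qed

\appendix
\section{Appendix: Changing the noise}
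\begin{lemma}\label{lem:noise}
\begin{enumerate}
\item[(a)] On $[s,T]\times\T_L$, let $h\in L^2$ be random. Suppose that the laws of $\xi$ and $\xi'=\xi+h$ are absolutely continuous with respect to $\gamma$. Almost surely, a field solves \eqref{eq:forced} with noise $\xi'$ and forcing $\theta'$ if and only if it does so with noise $\xi$ and forcing $\theta'+h$.
\item[(b)] Let $\xi,\xi'$ be white noises on $I\times\R^d$ that agree after $t_0$. Let $u,u'$ be solutions with these noises and with forcings $\theta,\theta'$, and suppose that $u(t_0)=u'(t_0)$. Then $u\one_{t\le t_0}+u'\one_{t>t_0}$ is a solution with noise $\xi$ and forcing $\theta\one_{t\le t_0}+\theta'\one_{t>t_0}$.
\end{enumerate}
\end{lemma}
\begin{proof}
In case (A) both statements are immediate from the weak formulation. In case (B), let $u'=Z'+(a')^{-1}(Y'+w')$ solve the equation with noise $\xi'$ and forcing $\theta'$. Along a subsequence, the coefficients of both mollified noises converge almost surely. Put
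\[u'_\e=Z'_\e+(a'_\e)^{-1}(Y'_\e+w'),\qquad v_\e=a_\e(u'_\e-Z_\e)-Y_\e,\qquad v=a(u'-Z)-Y,\]
where $a_\e,Y_\e$ are the coefficients of $\xi_\e$, and similarly with primes. Then $u'_\e$ solves the mollified equation with noise $\xi'_\e$ and the forcing
\[(a'_\e)^{-1}\big(\cL_{b'_\e}w'-F'_\e(w')\big),\]
which tends to $\theta'$ locally in $L^2$. For mollified noise the change of variables is an identity. So $v_\e$ solves \eqref{eq:w} for the noise $\xi_\e$, with this forcing plus $\xi'_\e-\xi_\e$.

In (a), $Z'_\e-Z_\e\to K*h$ in $\W$. Hence $v_\e\to v$ in $C_tL^4_x$, and $F_\e(v_\e)\to F(v)$ in $L^2$. The linear estimate bounds $v_\e$ in $\W$, so $v\in\W$ solves \eqref{eq:w} with forcing $\theta'+h$. The converse follows by symmetry.

In (b), $Z'-Z$ is smooth for $t>t_0$. The same argument with interior estimates shows that $v$ solves \eqref{eq:w} there, with forcing $\theta'$. After $t_0$, the difference $Z'-Z$ solves a heat equation with a smooth source. Its value at $t_0$ is in $L^4_{\rm loc}$, because $u(t_0)=u'(t_0)$. So $v$ is continuous in $L^4_{\rm loc}$ up to $t_0$, and $v(t_0)=w(t_0)\in H^1_{\rm loc}$. By the linear estimate, $v$ is locally in $\W$ up to time $t_0$. It can therefore be joined to $w$.
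\end{proof}

\end{document}
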